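\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.06in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Groups of finite rank and positive Ricci curvature]
{Groups of finite rank and fundamental groups in positive Ricci curvature}
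\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a group is the fundamental group of a complete manifold with
positive Ricci curvature if and only if it is virtually nilpotent and has
finite rank. In particular, the rational Heisenberg group occurs, so the
failure of Milnor's conjecture is not a purely abelian phenomenon. Every
abelian group of rank $r$ occurs in dimension $r+4$; thus $\Q$ occurs in
dimension five. In dimension four we realize $C_{2^\infty}\times\Z/k$ for
every odd $k$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1968 Milnor asked whether nonnegative Ricci curvature forces the
fundamental group of a complete manifold to be finitely generated
\cite{Milnor}. A positive answer would have completed the list of these
groups. Indeed, a finitely generated one is virtually nilpotent by
\cite{Milnor,Gromov}, and Wei \cite{Wei} and Wilking \cite{Wilking} realized
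every finitely generated virtually nilpotent group with positive Ricci
curvature. The answer is positive up to dimension three; see \cite{Liu}. In
every dimension, Kapovitch and Wilking \cite{KW} showed that the fundamental
group is virtually nilpotent and that its finitely generated subgroups need
a bounded number of generators.

Bru\`e, Naber and Semola disproved the conjecture. They realized all
subgroups of $\Q/\Z$ in dimension seven \cite{BNS7}, and $\Q/\Z$ in
dimension six \cite{BNS6}. Wu and Yan \cite{WY} then reached the lowest
possible dimensions, with $\Ric>0$: the Pr\"ufer group
$C_{2^\infty}=\Z[1/2]/\Z$ occurs in dimension four, and all subgroups of
$\Q/\Z$ occur in dimension five. All of these groups are abelian torsion
groups of rank one. It was asked in \cite{BNS6,BNSnil} whether infinite
generation is always of abelian origin, for instance whether $\pi_1(M)$
always has a normal abelian subgroup with finitely generated quotient.

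In this paper we determine all the groups that occur. Finite generation has
to be replaced by the following condition.

\begin{definition}
A group has \emph{rank at most $r$} if each of its finitely generated
subgroups can be generated by $r$ elements. It has \emph{finite rank} if this
holds for some $r$.
\end{definition}

This is the Pr\"ufer rank. Both $\Q$ and $\Q/\Z$ have rank one. Our main
result says that the restrictions found by Kapovitch and Wilking are the only
ones.

\begin{theorem}\label{thm:main}
For a group $\Gamma$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Gamma$ is the fundamental group of a complete manifold with
$\Ric\ge0$.
\item $\Gamma$ is the fundamental group of a complete one-ended manifold
with $\Ric>0$.
\item $\Gamma$ is virtually nilpotent and has finite rank.
\end{enumerate}
If $\Gamma$ has a nilpotent subgroup of index at most $k$, class at most $c$
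and rank at most $r$, then the dimension in \textup{(ii)} can be bounded in
terms of $k,c,r$ alone.
\end{theorem}

Conversely, $k,c,r$ are bounded in terms of the dimension by \cite{KW}. The
theorem answers the question of Bru\`e, Naber and Semola in the negative.

\begin{corollary}
There is a complete manifold $M$ with $\Ric>0$ such that $\pi_1(M)/A$ is
infinitely generated for every normal abelian subgroup $A$.
\end{corollary}

\begin{proof}
The Heisenberg group $H_3(\Q)$ is a central extension of $\Q^2$ by $\Q$, so
it is nilpotent of rank at most three. The image in $\Q^2$ of an abelian
subgroup $A$ lies in a line. If $A$ is normal, $H_3(\Q)/A$ therefore maps
onto $\Q$.
\end{proof}

The dimensions produced by the proof of Theorem~\ref{thm:main} are large.
For abelian groups a second construction is much more economical.

\begin{theorem}\label{thm:abelian}
Let $r\ge1$. Every abelian group of rank at most $r$ is the fundamental
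group of a complete, orientable, one-ended $(r+4)$-manifold with $\Ric>0$.
In particular, every subgroup of $\Q$ occurs in dimension five.
\end{theorem}

The five-dimensional theorem of Wu and Yan is the case of torsion groups
with $r=1$. For $\Q^r$ the dimension is within one of the optimum, since
Anderson's bound $b_1\le n-3$ for $\Ric>0$ \cite{Anderson}, applied to the
cover with group $\Z^r$, gives $n\ge r+3$. We also enlarge the list of
examples in dimension four.

\begin{theorem}\label{thm:four}
For every odd $k\ge1$, the group $C_{2^\infty}\times\Z/k$ is the fundamental
group of a complete, orientable, one-ended $4$-manifold with $\Ric>0$.
\end{theorem}

\begin{remark}
We do not determine the least dimension in which a given group occurs. In
particular, we have not decided whether $\Q$, $\Q/\Z$ or $C_{3^\infty}$
occurs in dimension four, so the question in \cite[Remark~1.6]{WY} remains
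open.
\end{remark}

\subsection{Sketch of the construction}
A nilpotent group of finite rank is a quotient of an increasing union of
lattices $\Lambda_0\lhd\Lambda_1\lhd\cdots$ in one nilpotent Lie group $N$,
with prime indices. We build the manifold from the inside out. After stage
$j$ it has an end with cross-section
$\Sp^m\times\Sp^b\times\Lambda_j\backslash N$, along which the nilmanifold
shrinks. The dimensions $m$ and $b$ depend only on $\dim N$. Passing to the
next stage takes three steps.

\emph{Step 1: enlarging the lattice.} The group
$\Lambda_{j+1}/\Lambda_j=\Z/p$ acts orthogonally on a ball in $\R^{m+1}$.
We remove small balls around a free orbit and form the associated flat bundle
over $\Lambda_{j+1}\backslash N$. Its inner boundary is the cross-section of
stage $j$. A single logarithmic potential gives the metric
(Lemma~\ref{lem:block}).

\emph{Step 2: removing the holonomy.} The outer boundary is a flat sphere
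bundle. In the nonabelian case its holonomy need not deform to the trivial
one through flat connections. However, the representation of $\Z/p$ can be
chosen so that the bundle is topologically trivial, with $m$ independent of
$p$ (Lemma~\ref{lem:rep}). We make $\Sp^m$ far smaller than the nilmanifold
and then pass through curved connections (Lemma~\ref{lem:untwist}).

\emph{Step 3: imposing relations.} An element of the lattice is killed by
surgery on a short loop. There is room for this surgery only in a finite
cover of the nilmanifold. We therefore perform it in a separate manifold,
bring that manifold up to the right lattice by Steps 1 and 2, and insert it
through an additional hole (Proposition~\ref{prop:relation}).

\subsection{Comparison with earlier constructions}
Shrinking nilmanifold fibers go back to Nabonnand \cite{Nabonnand} and Wei
\cite{Wei}, and the reduction from virtually nilpotent to nilpotent groups
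follows Wilking \cite{Wilking}. The alternation of branching and untwisting,
helped by an auxiliary sphere, is due to Bru\`e, Naber and Semola
\cite{BNS7}. Working on the quotient, with mapping tori and a holonomy
interpolation, follows Wu and Yan \cite{WY}. Finite Heisenberg groups were
realized, up to an extension of degree two, in dimension nine in
\cite{BNSnil}. Surgery in positive Ricci curvature was developed by Sha--Yang
\cite{ShaYang} and Wraith \cite{Wraith}; we prove the version we need.

Abelian groups can be obtained from the known examples if one accepts a
larger dimension and $\Ric\ge0$. For instance, if $\pi_1(M)=\Q/\Z$, then
$\Q$ acts freely and properly on $\widetilde M\times\R$. This gives $\Q^r$
in dimension $6r$. The device has no evident analogue for $H_3(\Q)$, in
which $H_3(\Z)$ is not normal.

The holonomy interpolation of \cite{WY} lengthens the circle until it
dominates the sphere. In our setting a loop of infinite order has to keep
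shrinking. For Theorem~\ref{thm:abelian} we instead shorten one rotation
circle of $\Sp^3$ by a Cheeger deformation \cite{Cheeger}.
Theorems~\ref{thm:abelian} and~\ref{thm:four} each use one cobordism from
\cite{WY}, stated where it is needed. Theorem~\ref{thm:main} does not depend
on that paper.

\subsection*{Organization of the paper}
Section~\ref{sec:algebra} contains the algebra, and Section~\ref{sec:tools}
the local geometric tools. Sections~\ref{sec:ends} and~\ref{sec:blocks}
carry out the three steps above, and Section~\ref{sec:complete} proves
Theorem~\ref{thm:main}. Theorems~\ref{thm:abelian} and~\ref{thm:four} are
proved in Sections~\ref{sec:abelian} and~\ref{sec:four}.

\section{Lattices and flat bundles}\label{sec:algebra}

We begin with the algebraic input. We use Mal'cev's theory of lattices in
nilpotent Lie groups \cite[Chapter~II]{Raghunathan}. Torsion-free covers
like the one below are studied, for minimax groups, in \cite{KL}.

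\begin{lemma}\label{lem:chain}
Let $\Gamma$ be nilpotent of class at most $c$ and rank at most $r$. There
are a simply connected nilpotent Lie group $N$, whose dimension is positive
and bounded in terms of $r$ and $c$, lattices
$\Lambda_0\le\Lambda_1\le\cdots$ in $N$, and a surjective homomorphism
$\bigcup_j\Lambda_j\to\Gamma$, such that each $\Lambda_j$ is normal in
$\Lambda_{j+1}$ and the index is one or a prime.
\end{lemma}

\begin{proof}
Each factor of the lower central series of $\Gamma$ is abelian of rank at
most $r$, so it embeds in $\Q^r\times(\Q/\Z)^r$. Hence $\Gamma$ is countable,
and it is an increasing union of $r$-generated subgroups $\Gamma_j$. Let $F$
be free nilpotent of class $c$ on $r$ generators. Choose surjections
$\pi_j\colon F\to\Gamma_j$ and, using freeness, endomorphisms $f_j$ of $F$
with $\pi_{j+1}f_j=\pi_j$. The group $\Z\times\varinjlim(F,f_j)$ is
torsion-free and nilpotent, and it maps onto $\Gamma$.

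Let $\Lambda_j$ be the product of $\Z$ with the image of the $j$-th copy of
$F$. The Hirsch lengths of these groups are nondecreasing and exceed that of
$F$ by at most one. After discarding finitely many terms they are constant,
and then all the indices are finite. Thus the $\Lambda_j$ are lattices in a
common Mal'cev completion $N$. Maximal subgroups of nilpotent groups are
normal and have prime index, so the chain can be refined as stated.
\end{proof}

The next lemma provides the representations used for branching. It is
essential that $a$ does not depend on $p$.

\begin{lemma}\label{lem:rep}
Let $d\ge1$ and $a=2d^d+d(d+1)+2$. For every prime $p$ there is a nontrivial
representation $\Z/p\to SO(a)$ with the following property. For every closed
connected $d$-manifold $Y$ and every homomorphism $\pi_1(Y)\to\Z/p$, the
associated flat vector bundle is trivial as a vector bundle.
\end{lemma}

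\begin{proof}
Let $L\to Y$ be the complex line bundle defined by $\Z/p\subset U(1)$, and
put $x=[L]-1\in K(Y)$. Then $(1+x)^p=1$, and $x^{d+1}=0$ because $Y$ is a
$d$-dimensional complex.

Suppose $p\le d$. The first relation gives $px\in x^2K(Y)$, hence $p^dx=0$.
So the sum of $p^d\le d^d$ copies of $L$ is stably trivial.

Suppose $p>d$. Then $x^p=0$, and the first relation says that $px$ times a
unit is zero. Thus $px=0$. Put $q=d(d+1)/2+1$. The equations
\[
 \sum_{i=1}^q\binom{k_i}{j}=0\qquad(1\le j\le d)
\]
are polynomial over $\mathbb F_p$, have no constant terms, and have degrees
adding up to $q-1$. By the Chevalley--Warning theorem they have a nonzero
solution. Since $[L^k]-1=\sum_{j=1}^d\binom kjx^j$, the bundle
$\bigoplus_iL^{k_i}$ is stably trivial.

In both cases the representation is independent of $Y$. Add trivial summands
until its real dimension is $a$. A stably trivial real bundle of rank $a>d$
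over $Y$ is trivial.
\end{proof}

\section{Ricci-positive gluing, twisting and surgery}\label{sec:tools}

This section collects three local operations. Second fundamental forms refer
to the outward normal, so that $\II>0$ means strict convexity. Throughout
the paper, $\chi\colon\R\to[0,1]$ is a fixed smooth function with $\chi=1$ on
$(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\begin{lemma}[Perelman \cite{Perelman}; see {\cite[Lemma~3.2]{WY}}]
\label{lem:glue}
Glue two Ricci-positive manifolds by an isometry between compact boundary
components. If the sum of the two second fundamental forms is positive
definite, the result has a smooth Ricci-positive metric that agrees with the
given ones outside any prescribed neighborhood of the gluing hypersurface.
\end{lemma}

Next, let $V\to(Y,g_Y)$ be a Euclidean vector bundle of rank $m+1\ge2$ with
a metric connection of curvature $F$, and let $f$ be a positive function on
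$Y$. The unit sphere bundle carries a metric for which the fibers are round
of radius $f$, the connection gives the horizontal spaces, and the projection
is a Riemannian submersion.

\begin{lemma}\label{lem:twist}
In adapted orthonormal frames, the Ricci tensor of this metric differs from
that of the warped product $g_Y+f^2g_{\Sp^m}$ by at most
\[
 C\bigl(f^2|F|^2+f|\nabla F|+|F(\nabla f,\cdot)|\bigr),
\]
where $C$ depends only on the dimensions.
\end{lemma}

\begin{proof}
Apply O'Neill's formulas \cite[Proposition~9.36]{Besse}. The fibers are
umbilic with mean curvature vector $-m\nabla\log f$, as in the warped
product. The integrability tensor is linear in $fF$. It enters the horizontal
and vertical blocks quadratically. In the mixed block it contributes
$\pm\frac12f^{-m-1}\operatorname{div}(f^{m+2}F)$, evaluated at the given
point of the fiber.
\end{proof}

The last operation fills a sufficiently short orbit by a Riemannian
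Schwarzschild metric.

\begin{lemma}\label{lem:surgery}
Let $k\ge1$, $q\ge3$ and $0\ne e\in\R^k$. Let $g$ be a Ricci-positive metric
on $\R^k\times D^q$ that is invariant under the translations of $\R^k$. For
every sufficiently small $\ell>0$, a tube around the central orbit in
$(\R^k/\Z\ell e)\times D^q$ can be replaced by
$\R^{k-1}\times D^2\times\Sp^{q-1}$, with the circles in direction $e$
bounding the disks, so that the result has a Ricci-positive metric equal to
$g$ near the boundary. This metric is invariant under $\R^k/\Z\ell e$, and
all stabilizers lie in $\R e/\Z\ell e$.
\end{lemma}

\begin{proof}
Write $(y,x)$ for the coordinates, and put $\varrho=|x|$, $n=k+q$ and
$\theta=1-\frac1{2n}$. After a linear change of coordinates preserving the
orbits, $e$ points along $\partial_{y_1}$ and $g=\hat g_0+O(\varrho)$, where
$\hat g_0$ is Euclidean. For $\mu>0$ set
\begin{equation}\label{eq:schw}
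 \hat g_\mu=V\dd y_1^2+V^{-1}\dd\varrho^2+\varrho^2g_{\Sp^{q-1}}
   +\dd y_2^2+\dots+\dd y_k^2,\qquad V=1-(\mu/\varrho)^{q-2}.
\end{equation}
This metric is Ricci-flat. It closes up smoothly at $\varrho=\mu$ when $y_1$
has period $4\pi\mu/(q-2)$.

Let $\varphi=\varrho^\theta$. For a metric $g'$ put
$\mathcal S_{g'}=(n-2)\Hess\varphi+(\Delta\varphi)g'$. Then
\begin{equation}\label{eq:conformal}
 \Ric(e^{-2\varepsilon\varphi}g')=\Ric(g')+\varepsilon\mathcal S_{g'}
   +\varepsilon^2(n-2)\bigl(\dd\varphi^2-|\dd\varphi|^2g'\bigr).
\end{equation}
For $\hat g_\mu$, the eigenvalues of $\Hess\varphi$ are
$\theta\varrho^{\theta-2}$ times
\[
 (\theta-1)V+\tfrac{q-2}2(1-V),\qquad \tfrac{q-2}2(1-V),\qquad V,\qquad0,
\]
and $\Delta\varphi=\theta\varrho^{\theta-2}(q-2+\theta V)$. Since
$0\le V\le1$ and $(n-2)(1-\theta)<\frac12$, we get
\begin{equation}\label{eq:S}
 \mathcal S_{\hat g_\mu}\ge\tfrac14\varrho^{\theta-2}\hat g_\mu
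 \qquad(\mu\ge0).
\end{equation}

\emph{Step 1: concentrating curvature.} We have
$\mathcal S_g=\mathcal S_{\hat g_0}+O(\varrho^{\theta-1})$. Choose a small
$\delta$ with $\mathcal S_g\ge\frac15\varrho^{\theta-2}g$ for
$\varrho\le\delta$. The last term of \eqref{eq:conformal} is
$O(\varepsilon^2\varrho^{2\theta-2})$, uniformly for all metrics used in this
proof. Fix $\varepsilon$ so small that this term is bounded by
$\frac\varepsilon{10}\varrho^{\theta-2}$ for $\varrho\le\delta$, and that
$e^{-2\varepsilon\chi(\varrho/\delta)\varphi}g$ is Ricci-positive for
$\varrho\ge\delta$. This metric is then Ricci-positive for all $\varrho>0$.

\emph{Step 2: flattening the background.} For $\delta'\ll\delta$, replace
$g$ by $g'=g+\chi(\varrho/\delta')(\hat g_0-g)$, keeping the conformal
factor. On $\{\varrho\le2\delta'\}$, uniformly in $\delta'$, the tensor
$g'-\hat g_0$ and its first two derivatives are $O(\varrho)$, $O(1)$ and
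$O(\varrho^{-1})$. Hence $\Ric(g')=O(\varrho^{-1})$ and
$\mathcal S_{g'}=\mathcal S_{\hat g_0}+O(\varrho^{\theta-1})$. As $\theta<1$,
the term $\varepsilon\mathcal S_{g'}$ dominates \eqref{eq:conformal} once
$\delta'$ is small.

\emph{Step 3: filling.} The metric is now
$e^{-2\varepsilon\varphi}\hat g_0$ for $\varrho\le\delta'$. By
\eqref{eq:conformal} and \eqref{eq:S}, $e^{-2\varepsilon\varphi}\hat g_\mu$
is Ricci-positive for $\mu\le\varrho\le\delta'$. On
$\delta'/2\le\varrho\le\delta'$ we have $\hat g_\mu\to\hat g_0$ smoothly as
$\mu\to0$, so a cutoff joins the two metrics when $\mu$ is small. Choose
$\mu$ to match the period $\ell|e|$. Every modification was invariant under
translations.
\end{proof}

\section{Ricci-positive ends with nilpotent fibers}\label{sec:ends}

We now describe the end that is reproduced at every stage. Fix a simply
connected nilpotent Lie group $N$ of dimension $d\ge1$. Let $a$ be as in
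Lemma~\ref{lem:rep}, and put $m=a-1$.

\subsection{The curvature formulas}
Let $\mathfrak n=\mathfrak n^1\supset\mathfrak n^2\supset\cdots$ be the
lower central series of the Lie algebra. Choose a basis $e_1,\dots,e_d$ and
integers $k_i$ such that $\mathfrak n^k$ is spanned by the $e_i$ with
$k_i\ge k$. Set
\[
 \mu_i=3^{k_i},\qquad\mu=\max_i\mu_i,\qquad A=\sum_i\mu_i,\qquad
 B=\sum_i\mu_i^2 .
\]
Let $g_\tau$ be the left-invariant metric for which the vectors
$E_i=e^{\mu_i\tau}e_i$ are orthonormal. If $e_l$ appears in $[e_i,e_j]$,
then $k_l\ge k_i+k_j$, so $\mu_l-\mu_i-\mu_j\ge3$. The structure constants
of the frame $(E_i)$ are therefore $O(e^{-3\tau})$, and
\begin{equation}\label{eq:nilflat}
 |\Ric(g_\tau)|\le Ce^{-6\tau}\qquad(\tau\ge0).
\end{equation}

Given a Riemannian manifold $(Z,h)$ and functions $w,\tau$ on it, consider
\begin{equation}\label{eq:G}
 G=h+e^{2w}g_{\Sp^b}+g_\tau\qquad\text{on }Z\times\Sp^b\times N .
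\end{equation}
The integer $b$ is fixed in \eqref{eq:constants} below. Write
$\mathcal L=\Delta_h+\langle\nabla(bw-A\tau),\nabla\,\cdot\,\rangle$ and
$D=\operatorname{diag}(\mu_i)$.

\begin{lemma}\label{lem:ricci}
The Ricci tensor of $G$ is block diagonal. Its blocks along $Z$, $\Sp^b$
and $N$ are
\begin{gather*}
 \mathcal R=\Ric_h-b(\Hess w+\dd w^2)+A\Hess\tau-B\dd\tau^2,\\
 (b-1)e^{-2w}-\mathcal Lw,\qquad\qquad\Ric(g_\tau)+(\mathcal L\tau)D .
\end{gather*}
\end{lemma}

\begin{proof}
The shape operator of an $N$-fiber in a direction $X\in TZ$ is $-X(\tau)D$.
The Gauss and Riccati equations therefore give the diagonal blocks exactly as
for a multiply warped product with warping functions $e^w$ and
$e^{-\mu_i\tau}$. By the Codazzi equation, $\Ric_G(X,E_j)$ is a multiple of
\[
 (\operatorname{div}D)(E_j)
 =\sum_i(\mu_i-\mu_j)\langle[E_j,E_i],E_i\rangle .
\]
Each summand vanishes because $[E_j,E_i]\in\mathfrak n^{k_i+1}$.
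\end{proof}

We call $(h,w,\tau)$ \emph{admissible} if $\mathcal R>0$ and
$\mathcal L\tau>0$. The remaining terms are controlled by rescaling.

\begin{lemma}\label{lem:scale}
Let $Z$ be compact and $(h,w,\tau)$ admissible. For all sufficiently large
$R$ and all $\sigma\ge0$, the triple
$(R^2h,\ w+\frac12\log R,\ \tau+\log R+\sigma)$ defines a Ricci-positive
metric \eqref{eq:G}.
\end{lemma}

\begin{proof}
After the change, $\mathcal L\tau$ and the eigenvalues of $\mathcal R$ are
bounded below by a positive multiple of $R^{-2}$, and
$\mathcal Lw=O(R^{-2})$. The term $(b-1)e^{-2w}$ is comparable to $R^{-1}$,
and $\Ric(g_\tau)=O(R^{-6})$ by \eqref{eq:nilflat}.
\end{proof}

\subsection{The standard end}
Now let $h=\dd s^2+e^{2u}g_{\Sp^m}$, where $u,w,\tau$ are functions of
$t=\log s$. We call $(u,w,\tau)$ a \emph{profile}. A dot denotes $\dd/\dd t$.
With
\[
 \gamma=\dot u,\qquad\beta=\dot w,\qquad\alpha=\dot\tau,\qquad
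 S=m\gamma+b\beta-A\alpha-1,
\]
the tensor $\mathcal R$ is diagonal, and
\begin{equation}\label{eq:profile}
\begin{aligned}
 s^2\mathcal R(\partial_s,\partial_s)
  &=m(\gamma-\gamma^2-\dot\gamma)+b(\beta-\beta^2-\dot\beta)
    -A(\alpha-\dot\alpha)-B\alpha^2,\\
 s^2\mathcal R|_{T\Sp^m}&=(m-1)s^2e^{-2u}-\dot\gamma-\gamma S,\\
 s^2\mathcal Lw&=\dot\beta+\beta S,\qquad
 s^2\mathcal L\tau=\dot\alpha+\alpha S .
\end{aligned}
\end{equation}
Fix the constants
\begin{equation}\label{eq:constants}
 \gamma_*=3\mu+3,\qquad b=4\bigl(m(\gamma_*^2+\gamma_*+1)+A+B+1\bigr),\qquad
 \lambda_0^{-2}=4m+b+2 .
\end{equation}
Note that $b$ is bounded in terms of $d$. Consider any profile with
\begin{equation}\label{eq:range}
 w=t/2,\qquad\tau=t,\qquad-\gamma_*\le\gamma\le2,\qquad|\dot\gamma|\le1,
 \qquad u\le t+\log\lambda_0 .
\end{equation}
Then $1\le S\le2m+b/2$, and the first two expressions in \eqref{eq:profile}
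are at least $1$. Multiplied by $s^2$, the $\Sp^b$-block of the Ricci tensor
is $(b-1)s-S/2$, and the $N$-block is at least $3-Cs^{-4}$. So there is
$s_0$, independent of the profile, such that
\begin{equation}\label{eq:margin}
 \Ric_G\ge s^{-2}G\qquad\text{for }s\ge s_0 .
\end{equation}

The \emph{standard profile} is $(u,w,\tau)=(t+\log\lambda_0,\,t/2,\,t)$. The
rescaling of Lemma~\ref{lem:scale} with $\sigma=0$ preserves it, replacing
$s$ by $Rs$. For a lattice $\Lambda\subset N$ and a homomorphism
$\phi\colon\Lambda\to SO(a)$, let
\[
 E(\Lambda,\phi)=\Lambda\backslash
 \bigl([s_0,\infty)\times\Sp^m\times\Sp^b\times N\bigr)
\]
with the standard profile, where $\Lambda$ acts on $\Sp^m$ through $\phi$ and
on $N$ by left translations. Its fundamental group is $\Lambda$. When $\phi$
is trivial we write $E(\Lambda)$ and call it the \emph{standard end}.

A profile is \emph{conical} if $u=t+\log\lambda$ with $\lambda$ constant,
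$\beta$ and $\alpha$ are constant, and
\begin{equation}\label{eq:conical}
 \alpha>0,\qquad b\beta(1-\beta)>A\alpha+B\alpha^2,\qquad
 (m-1)\lambda^{-2}>m-1+b\beta-A\alpha .
\end{equation}
These inequalities imply $S>0$. By \eqref{eq:profile}, when $\alpha>0$ they
are equivalent to admissibility. The standard profile is conical.

\begin{lemma}\label{lem:join}
Given two conical profiles, there is an admissible profile that equals the
first for $t\le t_0$ and the second for $t\ge t_1$. Either $t_0$ or $t_1$
may be prescribed.
\end{lemma}

\begin{proof}
The first two conditions in \eqref{eq:conical} define a convex set of pairs
$(\beta,\alpha)$, and the third holds for small $\lambda$ and persists when
$\lambda$ decreases. So the set of solutions $(\lambda,\beta,\alpha)$ is open
and path connected. Join the two triples by a smooth path that is constant
near its ends, and run through it in time $T$, starting at $t_0$. Set
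$u=t+\log\lambda$, and obtain $w,\tau$ by integrating $\beta,\alpha$. Then
$\gamma-1$, $\dot\gamma$, $\dot\beta$ and $\dot\alpha$ are $O(1/T)$, so
\eqref{eq:profile} shows that the profile is admissible for large $T$.

At the end of the path, $w$ and $\tau$ differ from the second profile by
constants. Remove these constants with a cutoff spread over a further long
interval; the same estimate applies. To prescribe $t_1$, carry out the
construction backward from $t_1$.
\end{proof}

\subsection{Removing the holonomy}
The wide range of $\gamma$ in \eqref{eq:range} lets us shrink $\Sp^m$ much
faster than the nilmanifold.

\begin{lemma}\label{lem:untwist}
Suppose that the flat bundle over $\Lambda\backslash N$ defined by $\phi$ is
trivial as a vector bundle. For every $s_1\ge s_0$ there is a Ricci-positive
metric on $E(\Lambda,\phi)$ that is unchanged for $s\le s_1$ and, for large
$s$, is isometric to $E(\Lambda)$ by a map covering the identity of
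$\Lambda\backslash N$.
\end{lemma}

\begin{proof}
In a global orthonormal frame the flat connection is $\dd+\omega$, where
$\omega$ is a fixed $\mathfrak{so}(a)$-valued one-form on
$\Lambda\backslash N$. Let $T$ be large. Choose a profile satisfying
\eqref{eq:range} as follows. It is standard for $s\le s_1$. Then $\gamma$
decreases to $-\gamma_*$ and stays there until $t=T+2$. Afterwards $\gamma$
increases to $2$, and finally returns to $1$ at the moment when $u-t$ is back
at $\log\lambda_0$. On $[T+1,T+2]$ we have $e^u\le Cs^{-\gamma_*}$, with $C$
independent of $T$.

Use the connection $\dd+\chi(t-T)\omega$ on the sphere bundle over
$[s_0,\infty)\times\Sp^b\times\Lambda\backslash N$. Its curvature $F$ is
supported in $T+1\le t\le T+2$. The orthonormal vectors along $N$ are
$s^{\mu_i}e_i$, and the Levi-Civita connection of the base has bounded
coefficients in an adapted frame. Since $\Lambda\backslash N$ is compact,
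\[
 |\omega|\le Cs^\mu,\qquad|F|\le Cs^{2\mu},\qquad|\nabla F|\le Cs^{3\mu}.
\]
By Lemma~\ref{lem:twist} with $f=e^u$, the Ricci tensor differs from that of
the untwisted profile by
$O(s^{4\mu-2\gamma_*}+s^{3\mu-\gamma_*})=O(s^{-3})$. By \eqref{eq:margin} it
is positive when $T$ is large. For $t\ge T+2$ the connection is the product
connection.
\end{proof}

\section{The equivariant cobordism and the relations}\label{sec:blocks}

We next construct the pieces that change the fundamental group. The following
notion records what is carried from one stage to the next.

\begin{definition}
Let $\Lambda\subset N$ be a lattice and $K\lhd\Lambda$. A
\emph{$(\Lambda,K)$-model} is a connected Ricci-positive manifold $M$ that is
the union of a compact domain and a part $\{s\ge s_1\}$ of $E(\Lambda)$, such
that the inclusion of this end induces a surjection $\Lambda\to\pi_1(M)$ with
kernel $K$. A \emph{truncation} of $M$ is obtained by deleting $\{s>s'\}$ for
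some $s'\ge s_1$.
\end{definition}

\begin{lemma}\label{lem:block}
Let a finite subgroup of $SO(a)$ preserve a finite, possibly empty, set
$\mathcal X\subset\R^a$ and act freely on it. Let $Z$ be a large ball with
small open balls around the points of $\mathcal X$ removed. Then $Z$ carries
an invariant admissible triple that is given by the standard profile near
each boundary sphere, with $\Sp^m$ the sphere of directions from its center.
The coordinate $s$ increases into $Z$ at the inner spheres and out of $Z$ at
the outer sphere.
\end{lemma}

\begin{proof}
For a function $U$ and a small $\varepsilon>0$, take
\begin{equation}\label{eq:potential}
 h=e^{-2\varepsilon U}|\dd x|^2,\qquad
 w=\frac{A+1}b\,\varepsilon U,\qquad\tau=\varepsilon U .
\end{equation}
On compact sets, with Euclidean derivatives on the right,
\[
 \mathcal R=\varepsilon\mathcal T(U)+O(\varepsilon^2),\qquad
 \mathcal L\tau=\varepsilon\Delta U+O(\varepsilon^2),\qquad
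 \mathcal T(U)=(a-3)\Hess U+(\Delta U)|\dd x|^2 .
\]
For $c\in\{0,1\}$, the Hessian of $\frac12\log(c+|x|^2)$ has $a-1$
eigenvalues equal to $(c+|x|^2)^{-1}$, and the last one is at least
$-(c+|x|^2)^{-1}$. It follows that the invariant function
\[
 U_0=\tfrac12\log(1+|x|^2)+\sum_{y\in\mathcal X}\log|x-y|
\]
satisfies $\mathcal T(U_0)\ge\Phi|\dd x|^2$ and $\Delta U_0\ge\Phi$, where
$\Phi=(1+|x|^2)^{-1}+\sum_y|x-y|^{-2}$.

Near $y\in\mathcal X$ we have $U_0=\log|x-y|+c_y+\psi_y$, where $\psi_y$ is
smooth and vanishes at $y$. Subtracting $\chi(|x-y|/\delta)\psi_y$ changes
the Hessian by $O(\delta^{-1})$, in a region where
$\Phi\ge(2\delta)^{-2}$. Near infinity we have
$U_0=(|\mathcal X|+1)\log|x|+\psi_\infty$, with
$\nabla^j\psi_\infty=O(|x|^{-1-j})$. Replacing $\psi_\infty$ by
$\chi(\delta|x|)\psi_\infty$ changes the Hessian by $O(|x|^{-3})$ where
$|x|\ge1/\delta$. For small $\delta$ we obtain an invariant function $U$ with
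$\mathcal T(U)>0$ and $\Delta U>0$, which is exactly logarithmic near each
$y$ and near infinity.

Place the boundary spheres of $Z$ inside these logarithmic regions. For small
$\varepsilon$ the triple \eqref{eq:potential} is admissible on $Z$. Near a
boundary sphere, $\varepsilon U=\varepsilon'\log\varrho+\mathrm{const}$,
where $\varrho$ is the distance to the center and $0<\varepsilon'<1$. With
$s$ a suitable multiple of $\varrho^{1-\varepsilon'}$, this is a profile with
$e^u=(1-\varepsilon')s$, with $\alpha=\varepsilon'/(1-\varepsilon')$, and
with $\beta$ constant. Being admissible, it is conical.
Lemma~\ref{lem:join} extends each collar to the standard profile, inward at
the inner spheres and outward at the outer sphere. We use the same extension
at all points of an orbit.
\end{proof}

\begin{proposition}\label{prop:dock}
Let $\Lambda'\lhd\Lambda$ be lattices such that the index is one or a prime.
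Let $M_1,\dots,M_k$, $k\ge0$, be $(\Lambda',K_i)$-models, and let $K$ be the
normal closure of $\bigcup_iK_i$ in $\Lambda$. Then there is a
$(\Lambda,K)$-model that contains isometric copies of arbitrarily prescribed
truncations of the $M_i$. Up to conjugation, the inclusions induce the
natural maps $\Lambda'/K_i\to\Lambda/K$.
\end{proposition}

\begin{proof}
If the index is a prime $p$, let $\phi$ be the composition of
$\Lambda\to\Lambda/\Lambda'\cong\Z/p$ with the representation of
Lemma~\ref{lem:rep}. Otherwise let $\phi$ be trivial. Apply
Lemma~\ref{lem:block} to a union $\mathcal X$ of $k$ free orbits of
$\Lambda/\Lambda'$. Rescale by a large $R$ as in Lemma~\ref{lem:scale}, with
$\sigma=0$, and form
\[
 W=\Lambda\backslash(Z\times\Sp^b\times N).
\]
This manifold is Ricci-positive. Since $Z$ is simply connected,
$\pi_1(W)=\Lambda$.

Each orbit in $\mathcal X$ gives one inner boundary component of $W$. The
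stabilizer of a point of $\mathcal X$ is $\Lambda'$, which acts trivially on
$Z$. So a collar of this component is a piece of $E(\Lambda')$, at a value of
$s$ proportional to $R$. For large $R$ we can therefore attach truncations of
the $M_i$, as large as we please, and the metric is smooth across the
boundary. The outer collar is a piece of $E(\Lambda,\phi)$. We attach the
rest of this end and apply Lemma~\ref{lem:untwist}. Van Kampen's theorem
gives the statements about fundamental groups.
\end{proof}

The case $k=0$ gives a $(\Lambda,1)$-model for every lattice. We now impose
one relation. We write $\ncl\xi$ for the normal closure of $\xi$ in the
lattice under consideration.

\begin{proposition}\label{prop:relation}
For every lattice $\Lambda$ and every $\xi\in\Lambda\setminus\{1\}$ there is
a $(\Lambda,\ncl\xi)$-model.
\end{proposition}

\begin{proof}
It suffices to find a $(\Lambda',\ncl\xi)$-model for some subgroup
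$\Lambda'\ni\xi$ of finite index. Indeed, $\Lambda'$ is joined to $\Lambda$
by a chain of normal inclusions of prime index, and
Proposition~\ref{prop:dock} applies to each of them.

\emph{Step 1: making $\xi$ short.} Lemmas~\ref{lem:block}
and~\ref{lem:scale} with $\mathcal X=\emptyset$, together with
\eqref{eq:margin}, give an admissible triple $(h,w,\tau)$ on $\R^a$ that is
standard outside a compact set. Moreover, the metric $G_\sigma$ defined by
$(h,w,\tau+\sigma)$ is Ricci-positive for every $\sigma\ge0$, because the
bound \eqref{eq:nilflat} only improves.

Use exponential coordinates on $N$ relative to the basis
$e^{\mu_i\sigma}e_i$. Its structure constants tend to zero as
$\sigma\to\infty$. Hence the group law converges smoothly on compact sets to
addition, and $G_\sigma$ converges to
\[
 G_\infty=h+e^{2w}g_{\Sp^b}+\sum_ie^{-2\mu_i\tau}\dd y_i^2 .
\]
The formulas of Lemma~\ref{lem:ricci}, without the term $\Ric(g_\tau)$, show
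that $G_\infty$ is Ricci-positive.

Let $X=\log\xi$, let $k$ be maximal with $X\in\mathfrak n^k$, and put
$\ell=e^{-3^k\sigma}$. In the rescaled coordinates, $X/\ell$ converges to the
component $X_0\ne0$ of $X$ along the basis vectors with $k_i=k$. Choose one
of the basis vectors that appear in $X_0$, and let $\mathfrak m$ be the span
of all the other basis vectors. Then $\mathfrak n^{k+1}\subset\mathfrak m$.
For $g\in N$,
\[
 \log\bigl(\exp(-yX/\ell)\,g\bigr)\equiv\log g-yX/\ell
 \pmod{\mathfrak n^{k+1}} .
\]
Therefore $(y,v)\mapsto\exp(yX/\ell)\exp v$ is a diffeomorphism
$\R\times\mathfrak m\to N$. In this chart $G_\sigma$ is independent of $y$,
and $\xi$ acts by $y\mapsto y+\ell$. As $\sigma\to\infty$, the chart converges
to the linear chart $(y,v)\mapsto yX_0+v$.

\emph{Step 2: surgery.} Fix a small coordinate ball in
$\R^a\times\Sp^b\times\mathfrak m$, and let $\mathcal U$ be its product with
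the $y$-axis. On $\mathcal U$ the $y$-invariant metrics $G_\sigma$ converge
uniformly with all derivatives to $G_\infty$. For large $\sigma$, a cutoff
replaces $G_\sigma$ by $G_\infty$ on a fixed smaller tube and preserves
positive Ricci curvature. Since $\ell\to0$, Lemma~\ref{lem:surgery} applies
to $G_\infty$ on that tube when $\sigma$ is large. Fix such a $\sigma$. We
have obtained a Ricci-positive surgery on $\langle\xi\rangle\backslash
\mathcal U$ that kills $\xi$.

\emph{Step 3: choosing the cover.} The quotient
$\langle\xi\rangle\backslash\mathcal U$ is compact. So the elements of
$\Lambda$ that move $\mathcal U$ to meet itself lie in finitely many double
cosets $\langle\xi\rangle\zeta_j\langle\xi\rangle$. By Mal'cev's theorem,
every subgroup of a polycyclic group is an intersection of subgroups of
finite index \cite[Chapter~1]{Segal}. Choose $\Lambda'\ni\xi$ of finite index
containing none of those $\zeta_j$ that lie outside $\langle\xi\rangle$. Then
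$\langle\xi\rangle\backslash\mathcal U$ embeds in
$\R^a\times\Sp^b\times\Lambda'\backslash N$, and we perform the surgery
there. The fundamental group becomes $\Lambda'/\ncl\xi$.

Outside a compact set the profile is standard, except that $\tau=t+\sigma$.
Replace this by $\tau=t+\sigma\chi(t/T)$ with $T$ large. Then $\tau\ge t$,
while $\alpha-1$ and $\dot\alpha$ are $O(1/T)$. By \eqref{eq:nilflat} and
\eqref{eq:profile} the Ricci curvature stays positive, and the end is now
standard.
\end{proof}

\section{Construction of the complete manifold}\label{sec:complete}

We assemble the models into one manifold. In what follows, note that a
complete noncompact manifold with $\Ric>0$ contains no line, by the splitting
theorem \cite{CG}, and so has one end.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (ii) implies (i). By \cite[Corollary~4]{KW}, the fundamental group of
an open $n$-manifold with $\Ric\ge0$ has a nilpotent subgroup of index at
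most $C(n)$ whose finitely generated subgroups have nilpotent bases of length
at most $n$. In particular they are generated by $n$ elements, so the whole
group has rank at most $n+C(n)$. Applying this to $M\times\R$ shows that (i)
implies (iii). It remains to deduce (ii) from (iii).

\emph{Step 1: the finite stages.} Suppose first that $\Gamma$ is nilpotent.
Take $N$ and $\Lambda_j$ from Lemma~\ref{lem:chain}, and let $K_j$ be the
kernel of $\Lambda_j\to\Gamma$. Then $\Gamma=\varinjlim\Lambda_j/K_j$. Put
$\Lambda_{-1}=\Lambda_0$ and $K_{-1}=1$, and let $M_{-1}$ be a
$(\Lambda_0,1)$-model.

Suppose that a $(\Lambda_j,K_j)$-model $M_j$ and a truncation
$D_j=\{s\le s_j\}$ have been chosen. Proposition~\ref{prop:dock} embeds
$\{s\le s_j+1\}$ in a $(\Lambda_{j+1},K')$-model, where $K'\subset K_{j+1}$.
The group $K_{j+1}$ is finitely generated, being a subgroup of a finitely
generated nilpotent group. Proposition~\ref{prop:relation} gives a
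$(\Lambda_{j+1},\ncl\xi)$-model for each element $\xi\ne1$ of a finite
generating set. Apply Proposition~\ref{prop:dock} with index one to all these
models together. The result is a $(\Lambda_{j+1},K_{j+1})$-model $M_{j+1}$
that contains the part $\{s\le s_j+1\}$ of $M_j$. Choose a truncation
$D_{j+1}$ containing that part.

\emph{Step 2: the limit.} The union $M=\bigcup_jD_j$ is a smooth noncompact
Ricci-positive manifold of dimension $a+b+d$. This dimension is bounded in
terms of $r$ and $c$. A path from $D_j$ to the complement of $D_{j+1}$ has
length at least one. Hence every bounded set lies in some compact $D_j$, and
$M$ is complete. We have $\pi_1(D_j)\cong\Lambda_j/K_j$, and the inclusions
induce the natural maps up to conjugation. Changing these isomorphisms
successively by inner automorphisms removes the conjugations. Thus
\[
 \pi_1(M)=\varinjlim\pi_1(D_j)\cong\varinjlim\Lambda_j/K_j=\Gamma .
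\]

\emph{Step 3: finite extensions.} In general, let $\Gamma_0\lhd\Gamma$ be the
normal core of the given nilpotent subgroup. Put $Q=\Gamma/\Gamma_0$ and
$l=|Q|\le k!$, and let $M_0$ be the manifold constructed above for
$\Gamma_0$. Embed $Q$ in $SU(l+1)$, and give this group a bi-invariant
metric. The wreath product $\Gamma_0^l\rtimes Q$ acts isometrically on the
simply connected Ricci-positive manifold
\[
 \widetilde M_0^{\,l}\times SU(l+1),
\]
where $Q$ permutes the first $l$ factors and acts on the last by left
translation. The action is free and properly discontinuous, and its quotient
is noncompact. By the Kaloujnine--Krasner theorem, $\Gamma$ embeds in the
wreath product. The quotient by $\Gamma$ has the required properties.
\end{proof}

\section{Abelian groups in dimension $r+4$}\label{sec:abelian}

For abelian groups we can dispense with $\Sp^b$ and take $m=3$. The branching
is then supplied by the following result, which builds on Perelman's necks.

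\begin{theorem}[Wu--Yan {\cite[Theorem~B.1]{WY}}]\label{thm:WY}
Let $p\ge2$ and $\varepsilon_*>0$, and let $P$ be a closed $4$-ball with $p$
disjoint open balls removed. There are a Ricci-positive metric on $P$ and an
isometry $\sigma$ of order $p$ with the following properties. The inner
boundary spheres are round of radius one, satisfy $\II>-\varepsilon_*$, and
are permuted cyclically by $\sigma$. The outer boundary is round and strictly
convex, and $\sigma$ acts on it as multiplication by $e^{2\pi i/p}$ on
$\Sp^3\subset\mathbb C^2$.
\end{theorem}

\subsection{Power ends}
Let $g_{\mathrm{fl}}$ be a Euclidean metric on $\R^r$, and consider
\begin{equation}\label{eq:abend}
 \dd s^2+\rho^2g_{\Sp^3}+f^2g_{\mathrm{fl}} .
\end{equation}
Dots again denote derivatives in $t=\log s$. Put $\gamma=\dot\rho/\rho$,
$\alpha=-\dot f/f$, $\lambda=\rho/s$ and $S=3\gamma-r\alpha-1$. The
eigenvalues of $s^2\Ric$ in the radial, spherical and flat directions are
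\begin{equation}\label{eq:abric}
 3(\gamma-\gamma^2-\dot\gamma)-r(\alpha-\dot\alpha+\alpha^2),\qquad
 2\lambda^{-2}-\dot\gamma-\gamma S,\qquad\dot\alpha+\alpha S .
\end{equation}
Set $\alpha_0=1/(100r)$. A \emph{power end} is a metric \eqref{eq:abend} on
$\{s\ge s_0\}$ with $\gamma=3/4$, $\alpha=\alpha_0$ and $\lambda\le1/2$. It
satisfies $\Ric\ge\alpha_0s^{-2}$, and $\lambda\to0$ along it. We use the
same name for its quotient by a lattice $\Lambda\subset\R^r$. We call the
quotient \emph{twisted} if $y\in\Lambda$ also acts on $\Sp^3$, as
multiplication by $e^{i\xi(y)}$ for a linear form $\xi$ on $\R^r$.

\begin{lemma}\label{lem:attach}
Let $(P,h)$ be a compact Ricci-positive $4$-manifold with a round, strictly
convex boundary sphere $\partial_oP$. Let $v$ be a function on $P$ that
satisfies $\Delta v>0$ and is constant on each boundary component. For small
$\varepsilon>0$, the metric $h+e^{-2\varepsilon v}g_{\mathrm{fl}}$ is
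Ricci-positive, and there is a power end whose boundary is isometric to
$\partial_oP\times\R^r$ such that the two second fundamental forms have
positive definite sum.
\end{lemma}

\begin{proof}
The Ricci tensor is $\Ric_h+O(\varepsilon)$ along $P$ and
$\varepsilon\Delta v+O(\varepsilon^2)$ along $\R^r$, with no mixed terms.
Choose $s_0$ at least twice the radius of $\partial_oP$, and so large that
$3/(4s_0)$ is less than every principal curvature of $\partial_oP$. Start the
power end at $s_0$. The sum of the second fundamental forms is block
diagonal. It is positive along $\Sp^3$, and along $\R^r$ it equals
$\alpha_0/s_0-\varepsilon\partial_\nu v$, which is positive for small
$\varepsilon$.
\end{proof}

\subsection{Removing the holonomy by a Cheeger deformation}
For a positive function $\Psi$ on a Riemannian manifold $(Y,g_Y)$, let
\[
 \mathcal R(\Psi)=\Bigl(\Ric_Y-\frac{\Hess\Psi}\Psi\Bigr)\oplus
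 \Bigl(-\frac{\Delta\Psi}\Psi\Bigr).
\]
This is the Ricci tensor of $g_Y+\Psi^2\dd\psi^2$ in an orthonormal frame.

\begin{lemma}\label{lem:cheeger}
If $\Psi^{-2}=\Psi_1^{-2}+\Psi_2^{-2}$ and $\nu=\Psi^2/\Psi_1^2$, then
\[
 \mathcal R(\Psi)\ge\nu\,\mathcal R(\Psi_1)+(1-\nu)\,\mathcal R(\Psi_2).
\]
\end{lemma}

\begin{proof}
Put $\vartheta=\dd\log(\Psi_1/\Psi_2)$. We have
$\dd\log\Psi=\nu\dd\log\Psi_1+(1-\nu)\dd\log\Psi_2$ and
$\dd\nu=-2\nu(1-\nu)\vartheta$. Hence
\[
 \frac{\Hess\Psi}\Psi=\nu\frac{\Hess\Psi_1}{\Psi_1}
 +(1-\nu)\frac{\Hess\Psi_2}{\Psi_2}-3\nu(1-\nu)\vartheta^2 .
\]
This identity and its trace give the inequality.
\end{proof}

\begin{proposition}\label{prop:abuntwist}
The metric of a twisted power end can be changed, outside any prescribed
compact set, to a Ricci-positive metric that is an untwisted power end over
the same torus for large $s$.
\end{proposition}

\begin{proof}
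Let $\psi_1,\psi_2$ be the arguments of $(z_1,z_2)\in\Sp^3$, and put
$z=|z_1|$. Then $g_{\Sp^3}=g_{\Sp^2_+}+z^2\dd\psi_1^2$, where $z$ is the
height function of the hemisphere $\Sp^2_+$. After the substitution
$\psi_j\mapsto\psi_j+\xi(y)$, the twisted end is the metric on
$[s_0,\infty)\times\Sp^3\times\Lambda\backslash\R^r$ obtained by replacing
each $\dd\psi_j$ by $\dd\psi_j+\omega$, where $\omega=\dd\xi$. We remove
$\omega$ from the first circle. The second circle is treated afterwards in
the same way, further out. Its twist can be undone locally by a change of
$\psi_2$, so it plays no role in the curvature computations.

\emph{Step 1: a comparison function.} Let
$g_Y=\dd s^2+\rho^2g_{\Sp^2_+}+f^2g_{\mathrm{fl}}$, and put
\[
 \Psi_1=\rho z,\qquad\Psi_2=e^{\eta(t)}\Omega(z),\qquad
 \Omega=1+\tfrac14\log(1+z).
\]
The function $\Psi_1$ gives the power end. On the unit hemisphere,
\[
 1\le\Omega\le2,\qquad|\nabla\Omega|\le\tfrac14,\qquad\Hess\Omega\le0,\qquad
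 \Delta\Omega=-\tfrac14 .
\]
Suppose that $\kappa=\dot\eta$ satisfies $-\frac18\le\kappa\le\frac98$ and
$|\dot\kappa|\le\frac1{100}$. Then $S_2=\frac12+\kappa-r\alpha_0$ lies in
$[\frac13,2]$. The diagonal blocks of $s^2\mathcal R(\Psi_2)$ are
\begin{align*}
 \text{radial:}\quad&\tfrac38+\kappa(1-\kappa)-\dot\kappa
     -r\alpha_0(1+\alpha_0)\ge\tfrac15,\\
 \text{hemisphere:}\quad&\lambda^{-2}(1-\Hess\Omega/\Omega)-\tfrac34S_2
     \ge\lambda^{-2}-2,\\
 \text{circle:}\quad&\lambda^{-2}/(4\Omega)-\dot\kappa-\kappa S_2
     \ge\tfrac18\lambda^{-2}-3,\\
 \text{flat:}\quad&\alpha_0S_2\ge\alpha_0/3 .
\end{align*}
The only mixed block lies between the radial direction and the hemisphere.
Its norm is
$|\kappa-\frac34|\lambda^{-1}|\nabla\Omega|/\Omega\le\frac14\lambda^{-1}$.
Since $\frac12\lambda^{-1}xy\le\frac18x^2+\frac12\lambda^{-2}y^2$, we get
$s^2\mathcal R(\Psi_2)\ge\alpha_0/3$ whenever $\lambda\le1/10$. By
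Lemma~\ref{lem:cheeger},
\begin{equation}\label{eq:cheegermargin}
 s^2\mathcal R(\Psi)\ge\alpha_0/3\qquad
 \text{for }\Psi^{-2}=\Psi_1^{-2}+\Psi_2^{-2}.
\end{equation}

We shall use metrics $g_Y+\Psi^2(\dd\psi_1+\zeta\omega)^2$ with
$\Psi^{-2}=\Psi_1^{-2}+\iota\Psi_2^{-2}$, where $\zeta(t)$ and $\iota(t)$ are
cutoffs. Such a metric differs from the smooth metric with $\Psi=\Psi_1$ by
\begin{equation}\label{eq:difference}
 -\frac{\iota\rho^4\Psi_2^{-2}}{1+\iota\rho^2z^2\Psi_2^{-2}}\,
 \bigl(z^2\dd\psi_1+z^2\zeta\omega\bigr)^2 .
\end{equation}
The coefficient is a smooth function of $s$ and $z=|z_1|$, and the one-form
is smooth and vanishes on $\{z_1=0\}$. So the metric is of class $C^2$, and
Ricci bounds proved for $z>0$ extend to $z=0$ by continuity.

\emph{Step 2: shortening the circle.} Choose $t_1$ beyond the prescribed
compact set, with $\lambda\le1/10$ for $t\ge t_1$. Take $\eta=\eta_0-t/8$
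and $\zeta=1$, and let $\iota$ increase from $0$ to $1$ on $[t_1,t_1+1]$.
For large $\eta_0$ the term \eqref{eq:difference} is $C^2$-small on this
compact region, so the Ricci curvature stays positive there. For
$t\ge t_1+1$ we have \eqref{eq:cheegermargin}, and
\[
 \Psi/f\le2e^\eta/f=O(s^{\alpha_0-1/8})\longrightarrow0 .
\]

\emph{Step 3: untwisting.} Let $\zeta=\chi(t-T)$. The curvature of the
connection is $F=\dd\zeta\wedge\omega$, so $|F|\le C/(sf)$ and
$|\nabla F|\le C/(s^2f)$. The function $\Psi$ is constant along $\R^r$, and
$|\partial_s\Psi|\le2\Psi/s$. Hence $|F(\nabla\Psi,\cdot)|\le C\Psi/(s^2f)$.
By Lemma~\ref{lem:twist}, the Ricci tensor changes by $O(\Psi/f)\,s^{-2}$.
By \eqref{eq:cheegermargin} it stays positive when $T$ is large.

\emph{Step 4: restoring the circle.} After $t=T+2$, increase $\kappa$ slowly
to $9/8$ and keep it there. Then $e^\eta/s\to\infty$. Let $\iota$ decrease
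to $0$ on $[t_2,t_2+1]$, with $t_2$ large. On this region, rescale by the
constant $\rho(t_2)^{-2}$. The power end then has uniformly bounded local
geometry, and \eqref{eq:difference} has $C^2$-norm $O(\rho^2e^{-2\eta})$.
So, in the original scale, the Ricci tensor differs from that of the power
end by $O(e^{-2\eta})=o(s^{-2})$, and it stays positive.

Finally, the metric is smooth outside a compact region. A $C^2$-close
smoothing there preserves positive Ricci curvature.
\end{proof}

\subsection{The induction}
We can now repeat the scheme of Section~\ref{sec:complete} with power ends.

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Let $\Gamma$ have torsion-free rank $r_0$ and $p$-ranks $r_p$. It contains
$\Z^{r_0}\times(\Z/p)^{r_p}$, so $r_0+r_p\le r$ for all $p$. Its divisible
hull therefore embeds in $\Q^{r_0}\times(\Q/\Z)^k=\Q^r/\Z^k$, where
$k=r-r_0$. Passing to a covering, it suffices to realize $\Q^r/\Z^k$.

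Choose lattices $\Z^r=\Lambda_0<\Lambda_1<\cdots$ with prime indices and
union $\Q^r$. We construct orientable Ricci-positive manifolds $M_j$, each
the union of a compact domain and an untwisted power end over
$\Lambda_j\backslash\R^r$, such that the end induces an isomorphism
$\Lambda_j/\Z^k\cong\pi_1(M_j)$. The manifold $M_{j+1}$ will contain any
prescribed truncation of $M_j$.

\emph{Step 1: the first stage.} Apply Lemma~\ref{lem:attach} to a ball $P$ of
radius $\pi/4$ in the unit $4$-sphere, with $v$ equal to minus the cosine of
the distance to the center. Over $k$ disjoint interior balls of $P$, apply
Lemma~\ref{lem:surgery} with $q=4$, in the first $k$ coordinate directions
and with a common small $\ell$. Each vector $\ell e_i$ is primitive in
$\ell\Z^r$. So the statement about stabilizers shows that the surgeries
descend to $P\times\ell\Z^r\backslash\R^r$. Attach the power end by
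Lemma~\ref{lem:glue}, and rescale the coordinates of $\R^r$ so that the
lattice is $\Z^r$. This gives $M_0$.

\emph{Step 2: making the end conical.} Far out on the end of $M_j$, choose a
positive function $y(t)$ that is initially $1$, satisfies
$-y/4\le\dot y\le0$, and is eventually a multiple of $e^{-t/4}$. Continue the
metric \eqref{eq:abend} with $\gamma=1-y/4$ and $\alpha=\alpha_0y$. Then
$\lambda\le1/2$, $1\le S\le2$ and $\dot\gamma\le y/16$. The three quantities
in \eqref{eq:abric} are at least
\[
 \tfrac38y-\tfrac1{50}y,\qquad5,\qquad\tfrac34\alpha,
\]
so the Ricci curvature stays positive. Since $y$ is integrable, $\lambda$
tends to some $\lambda_\infty>0$. Multiplied by $\rho$, the principal
curvatures of the slices are
\begin{equation}\label{eq:limits}
 \gamma\lambda\to\lambda_\infty\ \text{ along }\Sp^3,\qquad
 -\alpha\lambda\to0\ \text{ along the torus.}
\end{equation}

\emph{Step 3: enlarging the lattice.} Take $(P,h,\sigma)$ from
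Theorem~\ref{thm:WY}, with $p=[\Lambda_{j+1}:\Lambda_j]$ and
$\varepsilon_*=\lambda_\infty/2$. As in \cite[Section~5]{WY}, we warp by
solutions of Dirichlet problems. Let $v_1$ be harmonic, equal to $1$ on the
outer sphere and to $0$ on the inner spheres. Let $\Delta v_2=1$ with $v_2=0$
on $\partial P$. Both functions are $\sigma$-invariant by uniqueness. By
Hopf's lemma, $v=Cv_1+v_2$ has $\partial_\nu v<0$ on the inner spheres when
$C$ is large. Fix $\varepsilon$ as in Lemma~\ref{lem:attach}.

Let $\Lambda_{j+1}$ act on $P\times\R^r$ by translations, and on $P$ through
$\Lambda_{j+1}/\Lambda_j\cong\langle\sigma\rangle$. The quotient $W$ is
orientable and has fundamental group $\Lambda_{j+1}$. Its inner boundary is
the product $\Sp^3\times\Lambda_j\backslash\R^r$. There, $\II$ is block
diagonal. It exceeds $-\lambda_\infty/2$ along the unit sphere, and along the
torus it equals $-\varepsilon\partial_\nu v$, which has a positive minimum.
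These quantities do not depend on $g_{\mathrm{fl}}$.

Truncate $M_j$ at a large $s$. Scale $W$ by $\rho(s)$ and choose its flat
metric so that the two boundaries are isometric. By \eqref{eq:limits},
Lemma~\ref{lem:glue} applies. To the outer boundary of $W$ attach the end
provided by Lemma~\ref{lem:attach}. The character $\Lambda_{j+1}\to\Z/p$
lifts to $\Z$, so this is a twisted power end.
Proposition~\ref{prop:abuntwist} now yields $M_{j+1}$, and van Kampen's
theorem gives $\pi_1(M_{j+1})=\Lambda_{j+1}/\Z^k$.

All pieces are orientable and are glued along connected hypersurfaces. As in
Step~2 of Section~\ref{sec:complete}, a union of suitable truncations is
complete and has fundamental group $\Q^r/\Z^k$.
\end{proof}

\section{Further groups in dimension four}\label{sec:four}

Here we keep the blocks of Wu and Yan and change their initial cap. We use
\cite[Proposition~7.1]{WY} in the following form. Given a product metric on
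$\Sp^1\times\Sp^2$ with round second factor, and given $\delta>0$, there is a
compact orientable Ricci-positive $4$-manifold with two boundary components.
The incoming one has the given metric and $\II>-\delta$. The outgoing one is
again such a product and is strictly convex. The fundamental group is $\Z$,
generated by the outgoing circle, and the incoming circle represents twice
the generator. The two components can be required to be separated by an
arbitrarily long cylinder.

\begin{lemma}\label{lem:cap}
For every $k\ge1$ there is a compact orientable Ricci-positive $4$-manifold
whose boundary is a strictly convex product $\Sp^1\times\Sp^2$ with round
second factor, and whose fundamental group is $\Z/k$, generated by the
boundary circle.
\end{lemma}

\begin{proof}
Let $(P,h)$ be a ball of radius $\pi/4$ in the unit $3$-sphere, with $k$
disjoint balls of radius $\delta$ removed. Arrange that they are permuted
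cyclically by a rotation of order $k$ about an axis through the center. The
inner spheres have radius $\sin\delta$ and $\II=-\cot\delta$.

Consider the four-dimensional metric \eqref{eq:schw} with $q=3$ on
$\{\varrho\le\varrho_0\}\cong D^2\times\Sp^2$. Its boundary is a strictly
convex product. The radius of $\Sp^2$ times its principal curvature is
$\sqrt{V(\varrho_0)}$, which exceeds $\cos\delta$ for large $\varrho_0$. By
\eqref{eq:conformal} and \eqref{eq:S}, a small conformal change makes the
metric Ricci-positive and preserves these properties. Scale it so that the
boundary $2$-sphere has radius $\sin\delta$.

With $v_1,v_2$ defined as in the previous section, put $v=Cv_1-v_2$. For
large $C$ we have $\partial_\nu v>0$ on the outer sphere. Since
$\Delta v=-1$, the metric $h+e^{2\varepsilon v}\dd y^2$ on $P\times\R$ is
Ricci-positive for small $\varepsilon$. Form the mapping torus of the
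rotation, choosing the period so that its inner boundary is isometric to the
boundary of $D^2\times\Sp^2$. There the principal curvature along the circle
is $O(\varepsilon)$, so Lemma~\ref{lem:glue} applies for small $\varepsilon$.
The inner circle is $k$ times a generator. The result thus has fundamental
group $\Z/k$. Its boundary is a strictly convex flat $\Sp^2$-bundle over a
circle, with a rotation as holonomy.

The metric $\dd s^2+\rho^2g_{\Sp^2}+f^2\dd y^2$ with $\rho=c_1s^{1/8}$ and
$f=c_2s^{1/2}$ has strictly convex slices and $\Ric\ge1/(8s^2)$. Attach its
twisted quotient by Lemma~\ref{lem:glue}, starting at a large $s$. Then remove
the holonomy by multiplying the connection form by $\chi(\log s-T)$. By
Lemma~\ref{lem:twist}, the Ricci tensor changes by $O(\rho/f)\,s^{-2}$, which
is harmless for large $T$. Truncate beyond this region.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
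Start with the manifold of Lemma~\ref{lem:cap} and attach blocks one after
another by Lemma~\ref{lem:glue}. At each step take $\delta$ smaller than the
least principal curvature of the current boundary, and keep a separating
cylinder of length one unchanged. The union is complete, orientable and
Ricci-positive. Its fundamental group is the direct limit of
$\Z/k\to\Z/2k\to\Z/4k\to\cdots$ under multiplication by two. For odd $k$ this
limit is $C_{2^\infty}\times\Z/k$.
\end{proof}

\end{document}
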